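# The Yamabe invariant of three-manifolds of positive scalar curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Yamabe invariant of every closed three-manifold $M$ that admits positive scalar curvature. It equals $m^{-2/3}\sigma(S^3)$, where $m$ is the largest order of a finite subgroup of $\pi_1(M)$, and only round conformal classes attain it. The main step is to show that every positive conformal class on a closed orientable three-manifold bounds a Poincaré–Einstein orbifold.

## 1. Introduction

For a closed connected three-manifold $M$, put
$$Y(M,[\gamma])=\inf_{u\ne0}\frac{\int_M (8|\nabla u|^2+R_\gamma u^2)}{(\int_M u^6)^{1/3}},\qquad \sigma(M)=\sup_{[\gamma]}Y(M,[\gamma]).$$
We write $L_\gamma=-8\Delta_\gamma+R_\gamma$, $v_0=\pi^2/4$ and $\sigma_0=\sigma(S^3)=24v_0^{2/3}$.

### Previous results

For orientable $M$ with $\sigma(M)\le0$, Perelman's work determines $\sigma(M)$; see [AIL]. In the positive case the following is known.

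- Both $S^2$-bundles over $S^1$ have $\sigma=\sigma_0$ (Kobayashi [Ko], Schoen [S]). For manifolds with $\sigma\ge0$, Kobayashi also proved
$$\sigma(M_1\#M_2)\ge\min\{\sigma(M_1),\sigma(M_2)\}.\tag{1}$$
- Bray and Neves [BN] proved $\sigma(\mathbb{RP}^3)=\sigma(\mathbb{RP}^2\times S^1)=2^{-2/3}\sigma_0$.
- Akutagawa and Neves [AN] computed $\sigma$ for all connected sums of the manifolds just listed. They showed that every other closed three-manifold except $S^3$ has $\sigma\le2^{-2/3}\sigma_0$.
- Recently Loren [Lo] proved Schoen's conjecture $\sigma(S^3/\Gamma)=|\Gamma|^{-2/3}\sigma_0$. Mazurowski, Wang, Yao and Zhou [MWYZ] independently presented a proof for lens spaces, including the equality case.

To my knowledge, no positive value was known for a nontrivial connected sum with a summand $S^3/\Gamma$, $|\Gamma|\ge3$. Examples are $L(3,1)\#L(3,1)$ and $L(3,1)\#(S^1\times S^2)$.

### New results

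**Theorem A.** *Let $M$ be a closed connected three-manifold, orientable or not, that admits positive scalar curvature. Let $m(M)$ be the largest order of a finite subgroup of $\pi_1(M)$. Then*
$$\sigma(M)=m(M)^{-2/3}\,\sigma(S^3).$$
*A conformal class attains $\sigma(M)$ if and only if it contains a metric of constant positive sectional curvature.*

In particular, (1) is an equality for three-manifolds with $\sigma>0$, and $\sigma$ is now known for all closed orientable three-manifolds.

A metric $g$ on the interior $X$ of a compact four-manifold $\bar X$ is *Poincaré–Einstein* (PE) if $\mathrm{Ric}_g=-3g$ and $\rho^2g$ extends to a smooth metric on $\bar X$ for some boundary defining function $\rho$. The induced conformal class on $\partial\bar X$ is its *conformal infinity*. Each $\gamma$ in this class determines a collar in which
$$g=\rho^{-2}(d\rho^2+g_\rho),\qquad g_\rho=\gamma-\rho^2P_\gamma+O(\rho^3),\qquad P_\gamma=\mathrm{Ric}_\gamma-\tfrac14R_\gamma\gamma,\tag{2}$$
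with $g_\rho$ smooth up to $\rho=0$ [FG, GL].

By Perelman [P], a closed orientable three-manifold of positive scalar curvature has the form
$$M=S^3/\Gamma_1\#\cdots\#S^3/\Gamma_\ell\ \#\ n(S^1\times S^2),\qquad \ell,n\ge0.\tag{3}$$

**Theorem B.** *Every conformal class with $Y>0$ on the manifold (3) is the conformal infinity of a PE orbifold metric on the boundary connected sum*
$$B^4/\Gamma_1\,\natural\cdots\natural\,B^4/\Gamma_\ell\ \natural\ n(S^1\times B^3),$$
*for a suitable identification of its boundary with $M$. For $\ell=0$ the filling is a smooth manifold.*

**Theorem C.** *Let $(X^4,g)$ be a connected PE manifold. Suppose some covering of $\bar X$ has a boundary component conformal to $S^3\setminus\Lambda$, where $\Lambda$ is compact of Hausdorff dimension less than $3/5$. Then $g$ is hyperbolic.*

### Method and credit

The underlying idea is Anderson's [A1]. By unique continuation at infinity, variations of the boundary metric span the cokernel of the linearized Einstein operator. Fillings can therefore be counted modulo 2, even when some are degenerate. Anderson developed the resulting degree theory in [A2], computing degrees from boundary metrics with large continuous symmetry groups.

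The papers [Lo, MWYZ] construct equivariant fillings of $B^4$ and evaluate the test function of Dutta–Javaheri and Li–Qing–Shi [DJ, LQS] at a fixed point. We follow that strategy. A general connected sum has no highly symmetric metric from which to start the count. We start instead from a Kleinian conformal structure with a small limit set, and Theorem C shows that its filling is unique.

We also need compactness. Related statements appear in [A2, CG1, CG2, Lo]. We give a direct equivariant proof, which builds boundary coordinates from Busemann functions. The use of Sobolev extremals at the boundary goes back to Chang and Ge [CG2]. No result of [A2, CG2, Lo, MWYZ] is assumed.

## 2. The hyperbolic model

Let $M$ be as in (3). Choose distinct points $c_1,\dots,c_\ell,c_1^\pm,\dots,c_n^\pm\in\mathbb R^3$, and consider the balls of small radius $\varepsilon$ about them.

Since $\Gamma_j$ acts freely on $S^3$, some round cap is disjoint from its translates. So, after an orientation-preserving Möbius conjugation, each nontrivial element of $\Gamma_j$ maps the closed exterior of the unit ball into the open unit ball. Conjugate again by $z\mapsto c_j+\varepsilon z$. For a fixed linear reflection $O$, put
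$$a_j(z)=c_j^++\varepsilon^2\,O(z-c_j^-)/|z-c_j^-|^2.$$

Let $G$ be generated by the $\Gamma_j$ and the $a_j$. Let $\Lambda$ be its limit set and $\Omega=S^3\setminus\Lambda$. Apply Klein's combination theorem [Ms] to the half-spaces of $\mathbb H^4$ over the balls. It shows that $G=\Gamma_1*\cdots*\Gamma_\ell*F_n$ is discrete, and that $(\mathbb H^4\cup\Omega)/G$ is the compact orbifold of Theorem B, with boundary $\Omega/G\cong M$.

**Lemma 1** (compare [SY]). *For small $\varepsilon$, we have $\dim\Lambda\le1/2$, and the conformal class of $\Omega/G$ contains a metric $\gamma_0$ of positive scalar curvature.*

*Proof.* Call the nontrivial elements of the $\Gamma_j$ and the maps $a_j^{\pm1}$ *letters*, and let $\nu$ be their number. Each letter maps the exterior of one ball, its source, into one of the balls. Its derivative is at most $q=C\varepsilon^2$ outside a fixed small neighborhood of the center of its source.

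Reduced words of length $j$ therefore give a cover of $\Lambda$ by at most $C\nu^j$ balls of radius at most $q^j$. Choose $\varepsilon$ so that $\nu q^{1/2}<1$. Then $\dim\Lambda\le1/2$.

The same estimate shows that $w=\sum_{a\in G}|a'|^{1/2}$, formed with spherical derivatives, converges at one point of $\Omega$. Hence it converges smoothly on compact subsets of $\Omega$. The metric $\gamma_0=w^4g_{S^3}$ is $G$-invariant, and $L_{S^3}w=6\sum|a'|^{5/2}>0$. ∎

Let $H=\Gamma_1\times\cdots\times\Gamma_\ell$, and let $F$ be the kernel of the natural map $G\to H$ that kills the $a_j$. By Kurosh's theorem $F$ is free. Put
$$\bar X=(\mathbb H^4\cup\Omega)/F,\qquad N=\partial\bar X=\Omega/F.$$
This is a compact manifold with the following properties.

- The group $H$ acts on $\bar X$, freely on $N$, and $N/H=M$.
- Each $\Gamma_j\subset H$ fixes a point of $X$.
- The set $\Omega$ is connected, since $\dim\Lambda<2$. Thus $N$ is connected and $\pi_1(N)\to\pi_1(\bar X)=F$ is onto.

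Let $g_{\rm hyp}$ be the hyperbolic metric on $X$. Fix the equivariant collar coordinates $(\rho,y)$ determined by $g_{\rm hyp}$ and $\gamma_0$, and extend $\rho$ to a positive invariant function on $X$.

Let $\mathcal P$ be the space of $H$-invariant metrics of positive scalar curvature on $N$, with the $C^\infty$ topology. A *normal filling* of $\gamma\in\mathcal P$ is an $H$-invariant PE metric on $X$ that has the form (2) near $N$ in these fixed coordinates.

## 3. Busemann functions

In Lemma 2, $X'$ is any connected Riemannian covering of any PE four-manifold, and $N'$ is its boundary. We lift the collar (2). Let $V(s)$ be the volume of a ball of radius $s$ in $\mathbb H^4$. A *ray* is a unit-speed minimizing geodesic defined on $[0,\infty)$.

The lemma refines [DJ, LQS]. The distributional argument for (b) also appears in [MWYZ].

**Lemma 2.** *Let $p\in X'$.*

*(a) The limit $b_p(y)=\lim_{q\to y}\big(d(p,q)+\log\rho(q)\big)$ exists and is locally Lipschitz on $N'$, and $|b_p-b_{p'}|\le d(p,p')$. Each $y\in N'$ is the endpoint of a ray $c$ from $p$. Every such ray satisfies $b_{c(t)}(y)=b_p(y)-t$.*

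*(b) The function $u_p=e^{-b_p/2}$ satisfies $L_\gamma u_p\le24u_p^5$ weakly.*

*(c) For compact $A\subset N'$, let $\Theta_p(A)\subset S^3$ be the set of initial directions of rays from $p$ that end in $A$. Then $8\int_Au_p^6\le|\Theta_p(A)|$. Moreover, for all $s>0$,*
$$\theta(p):=\frac1{v_0}\int_{N'}u_p^6\ \le\ \frac{\operatorname{vol}B(p,s)}{V(s)}\ \le\ 1.\tag{4}$$

*Proof.* (a) Put $r=-\log\rho$ and $d=d(p,\cdot)$. Choose $\rho_1$ so that $r$ is convex on the collar $\{\rho\le\rho_1\}$ and $p$ lies outside it. Once a geodesic from $p$ enters this collar, $r$ is nondecreasing along it.

Let $\xi$ be its tangential momentum, measured with $g_\rho$. Hamilton's equations give
$$\dot r^2+\rho^2|\xi|^2=1,\qquad \tfrac{d}{dt}|\xi|^2=\dot\rho\,(\partial_\rho g_\rho^{ij})\xi_i\xi_j.$$
At entry $|\xi|\le1/\rho_1$, so $|\xi|\le C$ afterwards. Hence $\dot r=1-O(\rho^2)$ and $|\dot y|_\gamma=O(\rho^2)$. In particular, after the geodesic crosses a small level $\rho$, its $y$-coordinate moves by only $O(\rho^2)$.

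It follows that, almost everywhere,
$$|\nabla_y(d+\log\rho)|\le C,\qquad|\partial_\rho(d+\log\rho)|\le C\rho.\tag{5}$$
Thus $d=r+b_p(y)+O(\rho^2)$, with $b_p$ locally Lipschitz. By the bound on the motion of $y$, minimizing segments from $p$ to $(\rho,y)$ subconverge to a ray ending at $y$. The remaining assertions follow from the definition of $b_p$.

(b) Laplacian comparison gives $\Delta d\le3\coth d$ in distributions. Therefore
$$(\Delta+\tfrac54)e^{-d/2}\ge-3e^{-d/2}/(e^{2d}-1).$$
Write $e^{-d/2}=\rho^{1/2}w$ and $dv_{g_\rho}=J\,dv_\gamma$. The inequality becomes
$$\rho\,\partial_\rho\Big(\frac{w_\rho}{\rho}\Big)+\Delta_{g_\rho}w+\frac{J_\rho}{J}\Big(w_\rho+\frac{w}{2\rho}\Big)+\frac{3w^5}{1-\rho^2w^4}\ge0.$$
Here $J_\rho/J=-\rho R_\gamma/4+O(\rho^2)$, and locally $w=u_p+O(\rho^2)$.

Test against $0\le\phi\in C_c^\infty(N')$. By (5), the function $B(\rho)=\rho^{-1}\int w_\rho\phi\,dv_\gamma$ is bounded. We obtain
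$$\rho B'+I+O(\rho)\ge0,\qquad I=\int\big(u_p\Delta_\gamma\phi-\tfrac18R_\gamma u_p\phi+3u_p^5\phi\big).$$
If $I<0$, then $B'\ge c/\rho$ near $0$ for some $c>0$, contradicting boundedness. So $I\ge0$.

(c) For large $T$, let $D_T$ be the set of collar points with $y\in A$ and $T\le d\le T+1$. Since $d=r+b_p+O(\rho^2)$,
$$\operatorname{vol}D_T=\Big(8\int_Au_p^6+o(1)\Big)\int_T^{T+1}\sinh^3t\,dt.$$
Let $\Theta_T$ be the set of directions of minimizing segments from $p$ to $D_T$. Bishop's inequality gives $\operatorname{vol}D_T\le|\Theta_T|\int_T^{T+1}\sinh^3t\,dt$.

By the bound on the motion of $y$, all limit points of the sets $\Theta_T$ lie in the compact set $\Theta_p(A)$. Hence $\limsup|\Theta_T|\le|\Theta_p(A)|$, which proves the first claim. The formula for $\operatorname{vol}D_T$ and Bishop–Gromov monotonicity give (4), because $8v_0=|S^3|$. ∎

**Corollary 3.** *Let $g$ be a normal filling of $\gamma\in\mathcal P$, and let $p\in X$ be fixed by a subgroup $\Gamma\subset H$. Then*
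$$Y(M,[\gamma])\le\sigma_0\big(\theta(p)/|\Gamma|\big)^{2/3}.$$

*Proof.* Testing (b) against $u_p$ shows that its Yamabe quotient on $N$ is at most $24(\int u_p^6)^{2/3}=\sigma_0\theta(p)^{2/3}$. The function descends to $N/\Gamma$, where its quotient is multiplied by $|\Gamma|^{-2/3}$.

Aubin's lemma states that a positive Yamabe constant strictly increases under a nontrivial connected finite covering [AN, §3.3]. Thus $Y(M,[\gamma])\le Y(N/\Gamma,[\gamma])$. ∎

## 4. Rigidity

*Proof of Theorem C.* Take $p$ in the covering $X'$, which we may assume connected. Restrict $u_p$ to the given boundary component and use conformal covariance. This gives a positive function $u$ on $S^3\setminus\Lambda$ such that, for the round metric,
$$Lu\le24u^5\ \text{ on }S^3\setminus\Lambda,\qquad \int u^6\le v_0\theta(p)\le v_0.$$

Since $\dim\Lambda<3-2\cdot\frac65$, there are smooth functions $0\le\chi_j\le1$, equal to $1$ near $\Lambda$, with $\chi_j\to0$ in $W^{2,6/5}$ [HP, Lemma 3.2]. Test the inequality against $(1-\chi_j)\phi$, where $0\le\phi\in C^\infty(S^3)$. Because $u\in L^6$, we may let $j\to\infty$. So $Lu\le24u^5$ holds in distributions on all of $S^3$.

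Let $v=L^{-1}(24u^5)\in W^{2,6/5}\subset W^{1,2}$. Positivity of the Green function gives $v\ge u$. The sharp Sobolev inequality gives
$$\sigma_0\|v\|_6^2\le\int vLv=24\int u^5v\le24\|u\|_6^5\|v\|_6.$$
Hence $\sigma_0\|u\|_6\le24\|u\|_6^5$, that is, $\int u^6\ge v_0$. So $\theta(p)=1$. By (4) and the equality case of Bishop's inequality, $X'$ is isometric to $\mathbb H^4$. ∎

**Corollary 4.** *Every normal filling $g$ of $\gamma_0$ is the pullback of $g_{\rm hyp}$ by a compactly supported equivariant diffeomorphism.*

*Proof.* By Lemma 1 and Theorem C, $g$ is hyperbolic. The Jacobi equation along the normal geodesics, together with (2), gives
$$g_\rho=\gamma_0\big((1-\tfrac12\rho^2P_{\gamma_0})\,\cdot\,,(1-\tfrac12\rho^2P_{\gamma_0})\,\cdot\,\big).$$
So $g=g_{\rm hyp}$ on a collar.

The lift of this collar to the universal cover is connected, since $\Omega$ is. Its identity map therefore extends uniquely to an isometry between the two lifted hyperbolic metrics. By uniqueness the extension commutes with $G$, so it descends to the required diffeomorphism. ∎

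## 5. The moduli space

### Conventions

In §§5–7, tensors on $X$ and $N$ are $H$-invariant. Norms on $X$ are taken with $g_{\rm hyp}$. Put $C^{j,\alpha}_s=\rho^sC^{j,\alpha}$, and fix $\alpha=1/2$, $\delta=5/2$ and $\delta'=11/4$.

The $C_b^\infty$ topology is uniform convergence of each covariant derivative. All metrics on $X$ are uniformly equivalent to $g_{\rm hyp}$ and, when smooth, have bounded derivatives. A tensor *vanishes at infinity* if it and all its derivatives tend to zero at $N$.

A map is *asymptotic to the identity* if near $N$ it equals $\exp V$, with $V$ vanishing at infinity. By interpolation, this holds whenever the map has bounded derivatives of all orders and its displacement tends to zero at $N$. An isometry between two of our metrics has derivatives bounded in terms of those metrics.

Let $\mathcal D$ be the group of equivariant diffeomorphisms of $X$ that are asymptotic to the identity. Define
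$$\mathcal E=\{(\gamma,\psi^*g):\gamma\in\mathcal P,\ g\text{ a normal filling of }\gamma,\ \psi\in\mathcal D\},\qquad\mathcal M=\mathcal E/\mathcal D.$$
Give $\mathcal E$ the $C^\infty\times C_b^\infty$ topology, and let $\Pi:\mathcal M\to\mathcal P$ be the projection.

We can *truncate* a map asymptotic to the identity by cutting off $V$ across $\{\eta<\rho<2\eta\}$, so that the map becomes the identity near $N$. The change tends to zero in $C_b^\infty$ as $\eta\to0$. Hence every element of $\mathcal E$ is a limit of normal fillings in its own orbit.

Put $K_\gamma=\rho^{-2}(d\rho^2+\gamma-\rho^2P_\gamma)$, and fix a cutoff $\chi(\rho)$ supported in the collar and equal to $1$ near $N$. For $(\gamma,g)\in\mathcal E$, the tensor $g-\chi K_\gamma$ vanishes at infinity. Such tensors form a separable metrizable space, and the quotient map $\mathcal E\to\mathcal M$ is open. So $\mathcal M$ is second countable, and convergent sequences in $\mathcal M$ lift to $\mathcal E$.

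A *background* for $\gamma$ is a metric $k$, not necessarily Einstein, of the form (2) near $N$. For $\gamma'$ near $\gamma$,
$$k_{\gamma'}=k+\chi(K_{\gamma'}-K_\gamma)$$
is a background for $\gamma'$. The formal computation behind (2) shows that $\mathrm{Ric}(k_{\gamma'})+3k_{\gamma'}$ lies in $C_3^{0,\alpha}$ and depends smoothly on $\gamma'$.

Let $\tau$ be the tension field of $\mathrm{id}:(X,g)\to(X,k)$, and put
$$Q(g,k)=\mathrm{Ric}_g+3g+\tfrac12\mathcal L_\tau g.$$
This operator is elliptic in $g$. Its linearization at $g=k$ is $\mathcal A_k=\frac12(\Delta_L+6)$, where $\Delta_L$ is the Lichnerowicz Laplacian.

We use three published results.

**(F1)** [Le, Theorems A and C, Proposition D]. For $0<s<3$, the operator $\mathcal A_k:C_s^{2,\alpha}\to C_s^{0,\alpha}$ is Fredholm of index zero. Its kernel is the $L^2$ kernel, and its range is the $L^2$ annihilator of that kernel. The kernel is zero when $k$ is hyperbolic. By averaging, these statements hold for invariant tensors.

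**(F2)** [GL, Lemma 2.2]. If $Q(g,k)=0$, $\mathrm{Ric}_g\le-g$, and $\tau\to0$ at $N$, then $\tau=0$. Hence $g$ is Einstein.

**(F3)** [CDLS, Theorem A]. Suppose $\mathrm{Ric}_g=-3g$, and $\rho^2g$ extends to a $C^2$ metric on $\bar X$ inducing a smooth metric $\gamma$ on $N$. Then there is a $C^1$ collar embedding $e$, equal to the identity on $N$, such that $e^*g$ has the smooth form (2).

### Normal form and harmonic gauge

**Lemma 5.** *(a) Let $e,e'$ be collars asymptotic to the identity. If $e^*g$ and $e'^*g$ both have the form (2), then $e=e'$ near $N$. In particular $\mathcal D$ acts freely on $\mathcal E$.*

*(b) Let $k$ be a background for $\gamma\in\mathcal P$. If $g$ is a smooth Einstein metric with $g-k\in C_\delta^{2,\alpha}$, then $(\gamma,g)\in\mathcal E$.*

*Proof.* (a) Transport $-\log\rho$ by $e$ and $e'$ to functions $r$ and $r'$. Near $N$ we have $r(q)=\lim_{T\to\infty}\big(T-d_g(q,\{r\ge T\})\big)$, and likewise for $r'$. Since $r-r'\to0$ at $N$, it follows that $r=r'$. Their gradient lines, and the endpoints of these lines on $N$, also agree. So $e=e'$. Finally, an isometry that is the identity on an open set is the identity.

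(b) Since $\delta>2$, the metric $\rho^2g$ is $C^2$ on $\bar X$ and equals $d\rho^2+\gamma$ along $N$. Take $e$ from (F3). Along $N$, the map $de$ is conformal, preserves the inward side, and fixes $TN$. So it is the identity there.

The hyperbolic displacement of $e$ therefore tends to zero, and $e$ is asymptotic to the identity. By (a) it is equivariant near $N$. Cutting off its vector field on the inner side extends its germ to an element of $\mathcal D$. ∎

**Lemma 6.** *Let $g_*$ be Einstein, with $g_*-\chi K_\gamma$ vanishing at infinity for some $\gamma$. There are $\epsilon>0$ and an open $C_b^\infty$ neighborhood $\mathcal U$ of $g_*$ with the following properties.*

*For $g,k\in\mathcal U$, there is a unique $V$ with $\|V\|_{C^{2,\alpha}}<\epsilon$ such that $f(g,k)=\exp^{g_*}V$ is harmonic from $(X,g)$ to $(X,k)$. This map is an equivariant diffeomorphism and depends continuously on $(g,k)$ in $C_b^\infty$. If $g-k=O(\rho^{\delta'})$ with all derivatives, the same holds for $V$.*

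*Proof.* Let $T(V,g,k)$ be the tension field of $\exp^{g_*}V$, parallel transported back to the base point. Its $V$-derivative at $(0,g_*,g_*)$ is $-\mathcal J$, where $\mathcal J=\nabla^*\nabla+3$.

The functions $1$ and $\min(\rho^{\delta'},\rho_1^{\delta'})$ are superharmonic for small $\rho_1$. Use them as barriers, together with Kato's inequality, exhaustion and Schauder estimates. This shows that $\mathcal J:C_s^{2,\alpha}\to C_s^{0,\alpha}$ is invertible for $s=0$ and $s=\delta'$.

The implicit function theorem with $s=0$ gives existence and uniqueness, and uniqueness gives equivariance. The map is a diffeomorphism because it is $C^1$-close to the identity. Schauder estimates give continuity in $C_b^\infty$.

For the last claim, write the equation as $\mathcal J'V=T(0,g,k)$, where $\mathcal J'=-\int_0^1D_VT(tV,g,k)\,dt$. The coefficients of $\mathcal J'$ are $C^{0,\alpha}$-close to those of $\mathcal J$, so $\mathcal J'$ is invertible for both weights. The right side is $O(\rho^{\delta'})$ with all derivatives. Hence $V\in C_{\delta'}^{2,\alpha}$, and Schauder estimates control the higher derivatives. ∎

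The next lemma upgrades unweighted convergence to weighted convergence.

**Lemma 7.** *Let $\mathcal U$ be as in Lemma 6. Suppose $(\gamma_i,g_i)\in\mathcal E$ converge to $(\gamma,g)\in\mathcal P\times\mathcal U$. Let $k\in\mathcal U$ be a background for $\gamma$, and put $k_i=k_{\gamma_i}$. Then $(\gamma,g)\in\mathcal E$. For large $i$, the orbit of $g_i$ contains a metric $k_i+h_i$ with*
$$Q(k_i+h_i,k_i)=0,\qquad h_i\to f(g,k)_*g-k\quad\text{in }C_\delta^{2,\alpha}.$$

*Proof.* By truncation we may assume that each $g_i$ is normal. Then $g_i-k_i=O(\rho^3)$, with constants depending on $i$.

By Lemma 6, $f_i=f(g_i,k_i)$ lies in $\mathcal D$. The tensor $h_i=f_{i*}g_i-k_i$ lies in $C_{\delta'}^{2,\alpha}$ and satisfies $Q(k_i+h_i,k_i)=0$. Also $f_i\to f=f(g,k)$ and $h_i\to h=f_*g-k$ in $C_b^\infty$. Hence $f\in\mathcal D$, and $h$ vanishes at infinity.

Write the equation as
$$\mathcal A_ih_i=-Q(k_i,k_i),\qquad \mathcal A_i=\int_0^1D_1Q(k_i+th_i,k_i)\,dt.$$
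The right side is bounded in $C_{\delta'}^{0,\alpha}$.

The operator $\mathcal A_k$ has closed range, and restriction to a large compact set is injective on its finite-dimensional kernel. So, for small $\rho_1$,
$$\|\phi\|_{C_{\delta'}^{2,\alpha}}\le C\|\mathcal A_k\phi\|_{C_{\delta'}^{0,\alpha}}$$
for all $\phi\in C_{\delta'}^{2,\alpha}$ supported in $\{\rho\le\rho_1\}$.

After decreasing $\rho_1$, the coefficients of $\mathcal A_i$ are as close as we like to those of $\mathcal A_k$ on this set, for all large $i$. The estimate then holds for $\mathcal A_i$ with constant $2C$. Applying it to a fixed cutoff times $h_i$ bounds $h_i$ uniformly in $C_{\delta'}^{2,\alpha}$.

Since $\delta<\delta'$, we get $h_i\to h$ in $C_\delta^{2,\alpha}$. Lemma 5(b) gives $(\gamma,f_*g)\in\mathcal E$, and hence $(\gamma,g)\in\mathcal E$. ∎

### Charts

**Lemma 8.** *Suppose $(\gamma_i,g_i)\to(\gamma,g)$ and $(\gamma_i,g_i')\to(\gamma,g')$ in $\mathcal E$, and $g_i=\psi_i^*g_i'$ with $\psi_i\in\mathcal D$. Then a subsequence of $\psi_i$ converges in $C_b^\infty$ to some $\psi\in\mathcal D$ with $g=\psi^*g'$. In particular $\mathcal M$ is Hausdorff.*

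*Proof.* The maps $\psi_i$ are uniformly bi-Lipschitz for $g_{\rm hyp}$. Since $\Omega$ is connected, they lift to maps of $\mathbb H^4$ whose boundary extensions fix the dense set $\Omega$. By the Morse lemma for quasi-geodesics, their displacements are uniformly bounded.

We claim that the displacements tend to zero at $N$, uniformly in $i$. Otherwise there are indices $i\to\infty$ and points $q_i\to N$ with $d(\psi_iq_i,q_i)\ge c>0$. In rescaled collar coordinates at $q_i$, both $g_i$ and $g_i'$ subconverge to the same hyperbolic metric. The maps $\psi_i$ subconverge to a nontrivial isometry of $\mathbb H^4$ with bounded displacement. No such isometry exists.

All derivatives of the $\psi_i$ are uniformly bounded, so Arzelà–Ascoli gives the subsequence. The orbit relation is therefore closed, and $\mathcal M$ is Hausdorff. ∎

**Proposition 9.** *Let $k$ be a normal filling of $\gamma_*$, and let $Z$ be a sufficiently small open neighborhood of $(\gamma_*,0)$ in*
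$$\{(\gamma,h)\in\mathcal P\times C_\delta^{2,\alpha}:Q(k_\gamma+h,k_\gamma)=0\}.$$
*Then $(\gamma,h)\mapsto[\gamma,k_\gamma+h]$ is a homeomorphism from $Z$ onto an open subset of $\mathcal M$.*

*Proof.* By Schauder estimates, $k_\gamma+h$ depends continuously on $(\gamma,h)\in Z$ in $C_b^\infty$. By (F2) it is Einstein with $\tau=0$, and by Lemma 5(b) it defines a point of $\mathcal E$.

Shrink $Z$ so that $k_\gamma$ and $k_\gamma+h$ lie in the neighborhood $\mathcal U$ of $k$ given by Lemma 6. Then $f(k_\gamma+h,k_\gamma)=\mathrm{id}$. By Lemma 7, any sequence in $\mathcal M$ converging to the image of a point of $Z$ eventually has preimages converging to that point. So the map is open.

Suppose it is not injective on any neighborhood of $(\gamma_*,0)$. Then there are distinct points $(\gamma_i,h_i)$ and $(\gamma_i,h_i')$ tending to $(\gamma_*,0)$, and $\psi_i\in\mathcal D$, with $k_{\gamma_i}+h_i=\psi_i^*(k_{\gamma_i}+h_i')$. Lemmas 8 and 5(a) give $\psi_i\to\mathrm{id}$.

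Both $\psi_i$ and $\mathrm{id}$ are harmonic from $k_{\gamma_i}+h_i$ to $k_{\gamma_i}$. Uniqueness in Lemma 6 gives $\psi_i=\mathrm{id}$ for large $i$, a contradiction. ∎

## 6. Compactness

**Proposition 10.** *The map $\Pi:\mathcal M\to\mathcal P$ is proper.*

*Proof.* Let $g_i$ be normal fillings of $\gamma_i$, where $\gamma_i\to\gamma\in\mathcal P$. We will show that, modulo $\mathcal D$, a subsequence converges in $C_b^\infty$ to a metric $g_*$.

This suffices. The limit is Einstein, and $g_*-\chi K_\gamma$ vanishes at infinity. Interpolating from $g_*$ to $K_\gamma$ far out gives backgrounds arbitrarily close to $g_*$. Lemma 7 then gives $(\gamma,g_*)\in\mathcal E$. Since $\mathcal M$ is second countable, sequential compactness implies compactness.

### Step 1. Bounded geometry

Corollary 3 gives a positive lower bound for $\theta_i(p)$, independent of $i$ and $p$. By (4), the metrics are uniformly noncollapsed at all scales. We exclude curvature blow-up by the argument of [CG1].

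If the curvatures are unbounded, rescale at points where $|\mathrm{Rm}|$ is at least half its supremum. A subsequence converges to a complete, nonflat, Ricci-flat manifold $W$ of Euclidean volume growth. Such a four-manifold has $\int|\mathrm{Rm}|^2<\infty$ [CN], and is therefore asymptotic to $\mathbb R^4/\Gamma$ for a finite group $\Gamma$ [BKN]. Volume comparison shows that $\Gamma\ne1$ and that $\pi_1(W)$ is finite.

A compact core of $W$ embeds in $X$. Since $\pi_1(X)$ is free, the embedding lifts to $\mathbb H^4\subset S^4$. By Mayer–Vietoris, the core is a rational homology ball. So $W$ has Euler characteristic $1$ and signature $0$.

By Crisp and Hillman [CH], if a nontrivial spherical space form $S^3/\Gamma$ embeds in $S^4$, then $\Gamma$ is the quaternion group of order 8 or the binary icosahedral group. The corresponding signature eta invariants have absolute values $3/4$ and $361/180$.

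The Gauss–Bonnet and signature formulas for Ricci-flat ALE spaces give [Na]
$$3\,|\mathrm{sign}(W)-\eta(S^3/\Gamma)|\le2\big(\chi(W)-1/|\Gamma|\big).$$
The left side is at least $9/4$ and the right side is less than $2$, a contradiction.

So the curvatures are uniformly bounded. Since the metrics are Einstein and noncollapsed, all derivatives of curvature are uniformly bounded, and the injectivity radii have a positive lower bound.

### Step 2. Concentration of $u_p$

For the metric $g_i$, define
$$x_i(p)=\big(\max_Nu_p\big)^{-2},\qquad\Phi_i(p)=(x_i(p),y_i(p))\in(0,\infty)\times N,$$
where $y_i(p)$ is a maximum point of $u_p$. Give the target the metric $\hat g_i=\rho^{-2}(d\rho^2+\gamma_i)$.

The function $\log x_i$ is 1-Lipschitz. For fixed $i$, the map $\Phi_i$ is the identity in collar coordinates sufficiently near $N$. Indeed, there $b_p\ge\log\rho(p)$, and equality at $y$ forces the ray from $p$ to $y$ to be a gradient line of $\rho$. Consequently the sets $\{x_i\ge a\}$, $a>0$, are compact.

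For $\zeta=(s,a)\in\mathbb H^4=(0,\infty)\times\mathbb R^3$, put
$$U_\zeta(z)=\Big(\frac{s}{s^2+|z-a|^2}\Big)^{1/2}.$$
Then $\int U_\zeta^6=v_0$. Since $-2\log U_\zeta(z)$ is the hyperbolic Busemann function,
$$d(\zeta,\zeta')=\sup_z\big|2\log\big(U_\zeta(z)/U_{\zeta'}(z)\big)\big|.\tag{6}$$

In this step and the next, take any sequence of indices, repetitions allowed, and points $p_i$ with $\lambda_i=x_i(p_i)\to0$. In $\gamma_i$-normal coordinates at $y_i(p_i)$, put $\tilde u_q(z)=\lambda_i^{1/2}u_q(\lambda_iz)$. Write $\tilde u_{q_i}\rightsquigarrow U$ if $\tilde u_{q_i}\to U$ in $L^6_{\rm loc}$ and $\limsup\tilde u_{q_i}(z_i)\le U(z)$ whenever $z_i\to z$.

*Claim: $\tilde u_{p_i}\rightsquigarrow U_{(1,0)}$ and $\theta_i(p_i)\to1$.*

We have $0<\tilde u_{p_i}\le1=\tilde u_{p_i}(0)$, and the rescaled boundary metrics converge to the Euclidean metric. By Lemma 2(b) and Caccioppoli's inequality, a subsequence converges weakly in $W^{1,2}_{\rm loc}$ and strongly in $L^6_{\rm loc}$. The limit $U$ satisfies
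$$0\le U\le1,\qquad-\Delta U\le3U^5,\qquad\int U^6\le v_0\liminf\theta_i(p_i)\le v_0.$$
The Laplacians of the $\tilde u_{p_i}$ are bounded below. So for $t\ge0$ and $s\le1$, the local maximum principle [GT, Theorem 8.17] gives
$$\sup_{B(z,s/2)}\tilde u_{p_i}\le t+Cs^{-3/2}\|(\tilde u_{p_i}-t)_+\|_{L^2(B(z,s))}+Cs^2.\tag{7}$$
Taking $z=0$, $t=0$ and $s$ small shows that $U\not\equiv0$.

Test the inequality for $U$ against $\phi_R^2U$, where $\phi_R$ is a standard cutoff between radii $R$ and $2R$. The error term satisfies $\int|\nabla\phi_R|^2U^2\le C\|U\|^2_{L^6(|z|\ge R)}\to0$. With the sharp Sobolev inequality, we obtain
$$3v_0^{2/3}\|U\|_6^2\le\int|\nabla U|^2\le3\|U\|_6^6.$$
Since $\int U^6\le v_0$, equality holds throughout and $\theta_i(p_i)\to1$. The Aubin–Talenti classification of extremals gives $U=U_\zeta$ for some $\zeta$.

Now (7), with $t>U(z)$ and $s$ small, gives $\tilde u_{p_i}\rightsquigarrow U$. In particular $U(0)=1=\max U$, so $\zeta=(1,0)$. The limit is independent of the subsequence, which proves the claim.

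### Step 3. The maps $\Phi_i$ converge to an isometry

By Step 1, Step 2 and (4), the spaces $(X,g_i,p_i)$ subconverge smoothly to $\mathbb H^4$. After dilating the coordinates by $\lambda_i^{-1}$, the targets based at $\Phi_i(p_i)$ also converge to $\mathbb H^4$.

*Claim: $\Phi_i$ subconverges locally uniformly to an isometry of $\mathbb H^4$.*

Suppose $d(p_i,q_i)\le D$. Then $e^{-D/2}\le u_{q_i}/u_{p_i}\le e^{D/2}$. Hence $x_i(q_i)$ is comparable to $\lambda_i$, and $u_{q_i}^6$ has a definite amount of mass within distance $\lambda_i$ of $y_i(p_i)$.

By Step 2 applied to $q_i$, all but an arbitrarily small part of its total mass lies within $O(\lambda_i)$ of $y_i(q_i)$. So the two maximum points are within $O(\lambda_i)$ of each other. Thus $\Phi_i(q_i)$ subconverges to some $\zeta\in\mathbb H^4$, and Step 2 gives $\tilde u_{q_i}\rightsquigarrow U_\zeta$.

For two such sequences, (6) and Lemma 2(a) give $d(\zeta,\zeta')\le\liminf d(q_i,q_i')$. By the Arzelà–Ascoli argument, $\Phi_i$ subconverges locally uniformly to a 1-Lipschitz map $\Phi:\mathbb H^4\to\mathbb H^4$.

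For the reverse inequality, fix $q,q'\in\mathbb H^4$ at distance $t$, points $q_i\to q$, and $\epsilon>0$. By Egorov's theorem, along a subsequence $\tilde u_{q_i}\to U_{\Phi(q)}$ uniformly on a compact set $A$ with $\int_AU_{\Phi(q)}^6>(1-\epsilon)v_0$.

By Lemma 2(c), the rays from $q_i$ that end in $A$, read in the rescaled coordinates, occupy a fraction at least $1-\epsilon$ of all directions. We can therefore choose such rays $c_i$, ending at points $z_i\to z\in A$, so that $c_i(t)\to q''$. Here $d(q',q'')$ is bounded by a quantity that tends to zero with $\epsilon$.

Lemma 2(a) gives $\tilde u_{c_i(t)}(z_i)=e^{t/2}\tilde u_{q_i}(z_i)$. In the limit,
$$U_{\Phi(q'')}(z)\ge e^{t/2}U_{\Phi(q)}(z).$$
By (6), $d(\Phi(q),\Phi(q''))\ge t$. Letting $\epsilon\to0$ shows that $\Phi$ preserves distances. This proves the claim.

### Step 4. A uniform collar

For small $x_0$, independent of $i$, the group $H$ acts freely on $\{x_i<x_0\}$. This is because $u_p^6$ concentrates near a single point of $N$, where $H$ acts freely. Choose $y_i$ to be Borel measurable and equivariant on this set.

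We smooth $\Phi_i$ by Karcher's method [Ka]. Fix a smooth cutoff $\beta\ge0$, equal to $1$ near $0$ and supported in $[0,1)$. Let $\Psi_i(p)$ be the minimum point, near $\Phi_i(p)$, of
$$\zeta\longmapsto\int_X\beta\big(d_{g_i}(p,q)\big)\,d_{\hat g_i}\big(\zeta,\Phi_i(q)\big)^2\,dv_{g_i}(q).$$
Along any sequence as in Step 3, this function converges smoothly in $(p,\zeta)$, since no derivative falls on $\Phi_i$. The limit has positive Hessian in $\zeta$, and by symmetry its minimum is at $\Phi(p)$.

So, after decreasing $x_0$, the map $\Psi_i$ is well defined, smooth and equivariant on $\{x_i<x_0\}$. It converges smoothly to $\Phi$ along every such sequence. Arguing by contradiction, we obtain for each $j$ the estimate
$$d(\Psi_i,\Phi_i)+|\nabla^j(\Psi_i^*\hat g_i-g_i)|_{g_i}\le\epsilon_j(x_i).\tag{8}$$
Here the functions $\epsilon_j$ are bounded and independent of $i$, and $\epsilon_j(t)\to0$ as $t\to0$. We may assume that $\epsilon_0\le1/10$. For each fixed $i$, the map $\Psi_i$ is asymptotic to the identity.

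By (8), $\rho\circ\Psi_i$ is within a factor $2$ of $x_i$. Fix a small $\rho_0<x_0/4$. Over $(0,\rho_0)\times N$, the map $\Psi_i$ is a proper local diffeomorphism, hence a covering. It has one sheet, because it is asymptotic to the identity.

Let $e_i$ be its inverse. By (8) and Arzelà–Ascoli, a subsequence of $e_i^*g_i$ converges in $C_b^\infty$ to a metric on $\{\rho\le\rho_0/2\}$. Truncate each $e_i$ so far out that this convergence is unaffected.

Now $e_i$ is the identity on some collar $\{\rho<\eta_i\}$. Choose a diffeomorphism $T_i$ that changes only $\rho$, is compactly supported in $\{0<\rho<\rho_0\}$, and maps $\{\rho\le\rho_0/2\}$ into $\{\rho<\eta_i\}$. Extend $e_iT_i^{-1}e_i^{-1}$ by the identity. Then $(e_iT_i^{-1}e_i^{-1})\circ T_i$ lies in $\mathcal D$ and equals $e_i$ on $\{\rho\le\rho_0/2\}$.

Pulling back by this map, we may assume that $g_i$ converges in $C_b^\infty$ on $\{\rho\le\rho_0/2\}$.

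### Step 5. The interior

Integrating Lemma 2(b) gives $24\max u_p^4\ge\min R_{\gamma_i}$. So $x_i\le C$ on $X$. Along a ray $c$ from $p$ to $y_i(p)$, we have $x_i(c(t))\le e^{-t}x_i(p)$. Hence every point is at uniformly bounded distance from the collar, and $\{\rho\ge\rho_0/8\}$ has uniformly bounded diameter.

By Step 1 and Cheeger–Gromov compactness, the spaces $(X,g_i)$, based at a fixed collar point, subconverge to some $(X_\infty,g_\infty)$. The $H$-actions subconverge too. The collar inclusions converge to an equivariant embedding $e_\infty$, and the complement of $e_\infty\{\rho<\rho_0/8\}$ is compact.

The comparison embeddings $\Xi_i$, from large compact subsets of $X_\infty$ into $X$, are asymptotically equivariant. They also satisfy $\Xi_ie_\infty\to\mathrm{id}$. Make them equivariant by taking the center of mass of their $H$-conjugates. Then interpolate along short geodesics between $\Xi_i$ and $e_\infty^{-1}$ over $\{\rho_0/4<\rho<\rho_0/3\}$.

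This gives proper equivariant local diffeomorphisms $\Xi_i:X_\infty\to X$, equal to $e_\infty^{-1}$ over $\{\rho\le\rho_0/4\}$, with $\Xi_i^*g_i\to g_\infty$. They have one sheet near $N$, so they are diffeomorphisms. For a fixed large $i_0$, the maps $\Xi_i\Xi_{i_0}^{-1}$ lie in $\mathcal D$, and the pullbacks of $g_i$ by them converge in $C_b^\infty$. ∎

## 7. Proof of Theorem B

We now use Anderson's transversality theorem. Let $E'$ be the linearization of $g\mapsto\mathrm{Ric}_g+3g$.

**(F4)** [A1, Theorem 4.1 and (4.28)]. Suppose that $N$ is connected, $\pi_1(N)\to\pi_1(\bar X)$ is onto, and $g$ is PE. For every nonzero $\kappa$ in the $L^2$ kernel of $\mathcal A_g$, there is a smooth symmetric tensor $s$ on $N$ with
$$\int_X\langle E'(\chi\rho^{-2}s),\kappa\rangle\,dv_g\ne0.$$

The integral reduces to a boundary pairing of $s$ with the leading coefficient of $\kappa$. That coefficient is nonzero by unique continuation at infinity [AH].

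The tensor $\kappa$ is transverse-traceless and $O(\rho^3)$ [A1, §3]. So adding an $O(\rho^2)$ tensor to $\chi\rho^{-2}s$ does not change the integral, and (F4) applies to our variations $k_\gamma$. If $\kappa$ is $H$-invariant, we may average $s$ over $H$.

By (F1), at each normal filling $k$ there are therefore finitely many invariant tensors $s_j$ for which
$$(a,h)\longmapsto Q\big(k_{\gamma+\sum a_js_j}+h,\ k_{\gamma+\sum a_js_j}\big)\in C_\delta^{0,\alpha}\tag{9}$$
has surjective derivative at the center of the chart of Proposition 9. After shrinking the chart, surjectivity holds at $a=0$ for every $(\gamma,h)$ in it. The $h$-derivative remains Fredholm of index zero.

Let $\gamma_1$ be a metric of positive scalar curvature in the given conformal class. Marques [Ma] proved that the space of such metrics on a closed orientable three-manifold is path-connected modulo diffeomorphisms. Since path components of that space are open, diffeomorphisms act transitively on them. After pulling back $\gamma_1$ by a diffeomorphism of $M$, we thus have a smooth path $\gamma_t$ in $\mathcal P$ from $\gamma_0$ to $\gamma_1$.

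Suppose that $\Pi^{-1}(\gamma_1)$ is empty. By Proposition 10, finitely many charts as above cover the preimage of the path. Collect all their tensors $s_j$, and put
$$\gamma_{t,a}=\gamma_t+t\sum a_js_j,\qquad\mathcal W_a=\{(t,z)\in[0,1]\times\mathcal M:\Pi(z)=\gamma_{t,a}\}.$$
For small $|a|$, properness shows that $\mathcal W_a$ is compact, is covered by these charts, and has no point with $t=1$. It is Hausdorff by Lemma 8.

For $0<t<1$, surjectivity in (9) shows that in each chart the solutions $(t,a,h)$ form a smooth manifold. Its dimension is one more than the number of parameters $a_j$. By Sard's theorem, we can choose a small $a$ that is a regular value of the projection $(t,a,h)\mapsto a$ in every chart. Then $\mathcal W_a\cap\{t>0\}$ is a topological one-manifold without boundary.

By Corollary 4, the only point of $\mathcal W_a$ with $t=0$ is the hyperbolic filling. There the $h$-derivative is invertible by (F1). So a neighborhood of this point in $\mathcal W_a$ is a half-open interval.

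Thus $\mathcal W_a$ is a compact one-manifold with exactly one boundary point, which is impossible. Hence $\gamma_1$ has a normal filling. Its quotient by $H$ is the required orbifold metric. ∎

## 8. Proof of Theorem A

### The orientable case

Write $M$ as in (3). By Kurosh's theorem, $m=m(M)$ is the largest of the orders $|\Gamma_j|$, or $1$ if $\ell=0$.

Let $[\gamma]$ have $Y>0$. By §7, after a diffeomorphism of $M$ it has a normal filling. By §2, a subgroup of $H$ of order $m$ fixes some point $p\in X$. Corollary 3 and (4) give
$$Y(M,[\gamma])\le\sigma_0\big(\theta(p)/m\big)^{2/3}\le m^{-2/3}\sigma_0.$$

Lifting test functions to $S^3$ shows that the round class on $S^3/\Gamma$ has $Y\ge|\Gamma|^{-2/3}\sigma_0$. Together with $\sigma(S^1\times S^2)=\sigma_0$ and (1), this gives $\sigma(M)\ge m^{-2/3}\sigma_0$. So the formula holds, and round classes attain it.

Conversely, suppose $[\gamma]$ attains it. Then $\theta(p)=1$, so $X$ is isometric to $\mathbb H^4$ by (4). Hence $F$ is trivial and $N=S^3$. The Codazzi equation for the level sets of $\rho$ shows that $P_\gamma$ is a Codazzi tensor, so $\gamma$ is locally conformally flat. By Kuiper's theorem, $(N,[\gamma])$ is the round conformal sphere. The finite conformal group $H$ preserves some round metric in this class, and that metric descends to $M$.

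### The nonorientable case

We first recall why every prime summand $M'$ of $M$ is a spherical space form, an $S^2$-bundle over $S^1$, or $\mathbb{RP}^2\times S^1$.

By (3) for the orientation cover, $\pi_1(M)$ is virtually free. So none of its subgroups is the fundamental group of a closed aspherical three-manifold. Assume that $M'$ is not an $S^2$-bundle, so that it is irreducible.

Suppose first that $M'$ contains no two-sided projective plane. Then $\pi_2(M')=0$ by the sphere and projective plane theorems [E]. Hence $\pi_1(M')$ is finite, and $M'$ is spherical [P].

Otherwise, cut $M'$ along a maximal family of disjoint, pairwise nonparallel, two-sided projective planes. Let $C$ be one of the pieces. Cap off the boundary spheres of its orientation cover. This gives a closed manifold $\hat C$ with an involution that has isolated fixed points.

If $\pi_2(\hat C)\ne0$, the equivariant sphere theorem [MY] gives an essential sphere that is either invariant or disjoint from its image. An invariant sphere through a fixed point has its sides interchanged, so it can be pushed off its image. We may therefore assume that the sphere projects to an embedded sphere or two-sided projective plane in $C$. Irreducibility or maximality then shows that it bounds a ball, a contradiction.

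So $\pi_2(\hat C)=0$, and $\pi_1(C)$ is finite. A compact nonorientable three-manifold with finite fundamental group has fundamental group $\mathbb Z_2$ [E]. Thus $\hat C=S^3$. The involution is conjugate to a linear one [DL], so $C=\mathbb{RP}^2\times[0,1]$. Hence $M'=\mathbb{RP}^2\times S^1$, which completes the list of summands.

The lower bound $\sigma(M)\ge m(M)^{-2/3}\sigma_0$ now follows from (1), Kurosh's theorem, and the values for the prime summands.

For the upper bound, let $[\gamma]$ have $Y>0$, and let $\hat M$ be the orientation cover. If $m(M)=1$, or if $m(M)$ is the order of the group of a spherical summand, then $m(\hat M)=m(M)$. Aubin's lemma and the orientable case give
$$Y(M,[\gamma])<Y(\hat M,[\gamma])\le m(M)^{-2/3}\sigma_0.$$

In the remaining case $m(M)=2$, and $M$ contains a two-sided projective plane. Every conformal class on such a manifold has $Y<2^{-2/3}\sigma_0$ [AN, Theorem 2.1(2)].

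So the formula holds and the supremum is not attained. Since every three-dimensional spherical space form is orientable, this also settles the equality case. ∎
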